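\documentclass[twoside,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\def\mC{{\mathbb C}}
\def\mF{{\mathbb F}}
\def\mP{{\mathbb P}}
\def\mQ{{\mathbb Q}}
\def\mR{{\mathbb R}}
\def\mZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\Pic{\operatorname{Pic}}
\def\Mod{\operatorname{Mod}}

\begin{document}

\title[Diffeomorphic surfaces with $K^2=7$]
{Diffeomorphic Surfaces of Different Deformation Type\\
with $K^2=7$ via Rational Blow-downs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct two simply connected minimal surfaces of general type with $K^2=7$ and $p_g=4$ which are diffeomorphic but not deformation equivalent. It follows that all minimal surfaces with these invariants are diffeomorphic. The diffeomorphism comes from rational blow-downs and the monodromy of quartic K3 surfaces containing six skew lines.
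\end{abstract}

\maketitle

\section{Introduction}
\label{sec-1}

R.~Friedman and J.~Morgan speculated that diffeomorphic algebraic surfaces are deformation equivalent~\cite{FM}. M.~Manetti found the first counterexamples~\cite{Man}, and F.~Catanese and B.~Wajnryb found simply connected ones among bidouble covers of a quadric~\cite{CW}. Very recently A.~Akhmedov and L.~Katzarkov showed that the two deformation types of Horikawa surfaces with $K^2=16m$ are diffeomorphic~\cite{AK} (see~\cite{AAK} for their symplectic structures). As far as we know, $K^2=16$ is the smallest value for which a simply connected counterexample of general type has been found.

A smaller candidate comes from the classification of surfaces with $p_g=4$, which goes back to Enriques. I.~Bauer proved that the moduli space of minimal surfaces with $K^2=7$ and $p_g=4$ has at most two connected components~\cite{Bau}. Whether it is connected was left open (see~\cite{BCP1} and \S3.3 in~\cite{BCP2}). These surfaces are known to be homeomorphic to each other (see the introduction of~\cite{CLP}).

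Here we prove that they are all diffeomorphic, although they form two deformation types. The diffeomorphism is obtained by writing two $4$-manifolds as fiber sums of the same pieces and absorbing the difference of the gluing maps into the monodromy of one piece. This general strategy is used for Lefschetz fibrations in~\cite{Aur,CW}. In our case the piece is a K3 surface with a curve of genus $3$ and six disjoint lines. We show in Section~2 that its monodromy is the whole mapping class group of a curve of genus $3$ with six marked points. In Section~3 we show that a certain hyperelliptic pencil of genus $3$ survives every deformation, and this separates the two deformation types.

The construction, carried out in Section~4, goes as follows. We take three lines on $\mP^1\times\mP^1$, either all from one ruling or two from one ruling and one from the other. Each choice gives a double cover with $K^2=4$ containing three disjoint $(-4)$-curves, and the rational blow-down of these curves is a complex surface with $K^2=7$. Next we degenerate the double cover to the union of a K3 surface and a conic bundle, so that each $(-4)$-curve breaks into two lines on the K3 surface and one conic. The result of Section~2 then gives a diffeomorphism carrying the first triple of $(-4)$-curves to the second. We obtain the following.

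\begin{theorem}
\label{thm-main}
There are simply connected surfaces $X_{\rm I}$ and $X_{\rm II}$ with ample canonical class, $K^2=7$ and $p_g=4$ such that
\begin{enumerate}
\item there is an orientation-preserving diffeomorphism $X_{\rm I}\to X_{\rm II}$ which preserves the canonical class, and
\item $X_{\rm I}$ and $X_{\rm II}$ are not deformation equivalent.
\end{enumerate}
\end{theorem}

The proof does not use Bauer's classification. Her bound on the number of connected components gives the following consequence.

\begin{corollary}
All minimal surfaces of general type with $K^2=7$ and $p_g=4$ are orientation-preservingly diffeomorphic, and they form exactly two deformation types.
\end{corollary}

\bigskip

\section{K3 surfaces with six lines}
\label{sec-2}

The purpose of this section is to extend diffeomorphisms of a curve of genus $3$ over a K3 surface, while preserving six lines and controlling the action on the normal bundle. All varieties are defined over $\mC$.

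\medskip

\noindent{\bf Definition.} A {\it K3 surface with six lines} is a tuple $(P,\Sigma,\ell_1,\dots,\ell_6)$, where $P$ is a K3 surface, $\Sigma\subset P$ is a smooth curve of genus $3$, and the $\ell_i$ are disjoint smooth rational curves with $\Sigma\cdot\ell_i=1$. We write $p_i=\Sigma\cap\ell_i$.

\medskip

\noindent{\bf Definition.} Fix $e=\pm1$. Let $\Sigma\subset T$ and $\Sigma'\subset T'$ be smooth compact connected curves on complex surfaces, with normal bundles isomorphic to $T_\Sigma^{\otimes e}$ and $T_{\Sigma'}^{\otimes e}$. These isomorphisms are unique up to constants. Let $\Phi:(T,\Sigma)\to(T',\Sigma')$ be a diffeomorphism preserving the orientations of the surfaces and of the curves. We call $\Phi$ {\it framed} if its normal derivative is homotopic, through bundle isomorphisms over $\Phi|_\Sigma$, to the isomorphism induced by $d(\Phi|_\Sigma)$.

\medskip

For a curve on a K3 surface we have $e=-1$. Suppose that $(T,\Sigma)$ moves in a smooth family with fixed $e$, together with some disjoint smooth curves transversal to $\Sigma$. Then Ehresmann's theorem gives, along any path in the base, a diffeomorphism preserving all these curves. It is framed by continuity. We call it {\it parallel transport}.

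We need the following known results.

\begin{proposition}[\cite{Nik,SD}]
\label{pro-K3}
Let $P$ be a K3 surface.
\begin{enumerate}
\item If a sum of $n>0$ disjoint smooth rational curves is divisible by $2$ in $\Pic(P)$, then $n=8$ or $16$.
\item An ample class $A$ with $A^2=4$ is very ample unless there is $x\in\Pic(P)$ with $x^2=0$ and $x\cdot A\in\{1,2\}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Theorem 3.22 in~\cite{Voi}, Lemma 1.5 in~\cite{Nor}]
\label{pro-pi}
\mbox{}
\begin{enumerate}
\item If a line $l\subset\mP^n$ meets a hypersurface $D$ of degree $d$ in exactly $d$ distinct points, then $\pi_1(l\setminus D)\to\pi_1(\mP^n\setminus D)$ is surjective.
\item Let $U\to W$ be a dominant morphism of smooth connected varieties with connected general fiber $F$. If every fiber outside a subset of codimension $2$ of $W$ has a smooth point, then $\pi_1(F)\to\pi_1(U)\to\pi_1(W)\to1$ is exact.
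\end{enumerate}
\end{proposition}

For a K3 surface with six lines, let $h$ be the class of $\Sigma$, let $k=4h-\sum\ell_i$, and let $\Lambda$ be the lattice spanned by $h,\ell_1,\dots,\ell_6$. Note that $h^2=k^2=4$ and $h\cdot k=10$.

\begin{lemma}
\label{lem-2.1}
Every K3 surface with six lines deforms to one with $\Pic(P)=\Lambda$. On such a surface $h$ and $k$ are very ample.
\end{lemma}

\begin{proof}
The discriminant of $\Lambda$ is $2^6\cdot7$. Hence, if $\Lambda$ is not primitive, then $\Pic(P)$ contains a nonzero class $\frac12(ah+\sum b_i\ell_i)$ with $a,b_i\in\{0,1\}$. Intersecting with $\ell_1$ gives $a=0$, and this contradicts Proposition~\ref{pro-K3}(1). So $\Lambda$ is primitive, and a very general small deformation of $P$ on which $\Lambda$ remains algebraic has Picard group $\Lambda$. The seven curves deform with $P$, since their line bundles have no higher cohomology.

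Assume now that $\Pic(P)=\Lambda$. For $x=ah+\sum b_i\ell_i$, put $\beta=\sum b_i$ and $\sigma=\sum b_i^2$. Then $\sigma\ge\max(|\beta|,\beta^2/6)$ and
\[
x\cdot h=4a+\beta,\qquad x\cdot k=10a+6\beta,\qquad \tfrac12x^2=2a^2+a\beta-\sigma .
\]
With $d=x\cdot h$ we have $\frac12x^2=a(d-2a)-\sigma$. If $d=0$ and $x^2=-2$, then $a=\beta=0$ and $\sigma=1$, which is impossible. If $d\in\{1,2\}$ and $x^2=0$, then $\sigma=0$ and $d=4a$, which is also impossible. So $h$ is very ample.

Suppose that $x$ is a $(-2)$-curve with $x\cdot k\le0$. Then $14a=6\,x\cdot h-x\cdot k>0$ and $\beta\le-5a/3$. Thus
\[
1=\sigma+a|\beta|-2a^2\ge \tfrac{7}{54}a^2 ,
\]
and $a\le2$. For $a=1$ we have $|\beta|\ge2$, and for $a=2$ we have $|\beta|\ge4$. In both cases $\sigma+a|\beta|-2a^2\ge2$, a contradiction. Hence $k$ is ample.

Finally, $x\cdot k$ is always even. If $x\cdot k=2$ and $x^2=0$, then $a=3j-1$, $\beta=2-5j$ and $\sigma=j(3j-1)$ for some integer $j$. The inequality $\sigma\ge\beta^2/6$ becomes $7j^2-14j+4\le0$, so $j=1$. Then $\sigma=2<|\beta|$, a contradiction. So $k$ is very ample.
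\end{proof}

In the situation of Lemma~\ref{lem-2.1}, $P$ is a quartic in $\mP^3$ and the $\ell_i$ are skew lines. Let $\cV$ be the space of quartic forms vanishing on the lines, a linear system which goes back to Todd~\cite{Tod}. Restriction to $P$ maps $\cV$ onto $H^0(P,k)$. Thus $\dim\cV=5$, that is, the lines impose independent conditions on quartics.

Fix a plane $\Pi$. Let $\cT$ be the space of tuples $(\ell_1,\dots,\ell_6,P)$, where the $\ell_i\not\subset\Pi$ are skew lines imposing independent conditions on quartics, and $P$ is a smooth quartic which contains them and is transversal to $\Pi$. It is open in a $\mP^4$-bundle over an irreducible variety, so it is connected. By Lemma~\ref{lem-2.1}, every K3 surface with six lines deforms to a member of $\cT$.

Recall that a pencil of plane quartics is a {\it Lefschetz pencil} if it is transversal to the discriminant. Equivalently, each singular member has only one singular point, which is a node and is not a base point.

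\begin{lemma}
\label{lem-2.2}
Six general lines in $\mP^3$ lie in a pencil of quartic surfaces whose general member is smooth and which cuts a Lefschetz pencil on $\Pi$.
\end{lemma}

\begin{proof}
The condition is open among sextuples imposing independent conditions. So it is enough to find such a pencil for the lines on a surface $P$ with $\Pic(P)=\Lambda$ and for some plane.

Let $\Omega_j\subset\mP^3$ be the closed set of points $x$ such that a singularity at $x$ imposes at most $j$ conditions on $\cV$. Since $P$ is smooth and $k$ is very ample, the number of conditions is $4$ on $P\setminus\bigcup\ell_i$ and $2$ on the lines. Hence $\dim\Omega_3\le2$, and $\Omega_1$ is finite because it misses $P$. Also $\dim\Omega_2\le1$, since no ample divisor on $P$ is supported on the lines. It follows that
\[
\{([F],x)\in\mP(\cV)\times(\mP^3\setminus\Omega_1) : F \text{ is singular at } x\}
\]
has dimension at most $3$. So the quartics with non-isolated singularities form a set of dimension at most $2$ in $\mP(\cV)=\mP^4$.

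Therefore the members of a general pencil in $\mP(\cV)$ have finitely many singular points altogether. Its base curve is reduced, as this holds for the pencil spanned by $P$ and a general member. A general plane misses those singular points and is transversal to the base curve.

For each member of the pencil, consider the planes which are tangent at two smooth points or have a degenerate tangency at one. By projective duality they form a set of dimension at most $1$. The union of these sets over the pencil has dimension at most $2$. Hence a general plane section is a Lefschetz pencil.
\end{proof}

Let $\Mod_{3,6}$ be the mapping class group of a closed oriented surface of genus $3$ with six ordered points.

\begin{lemma}
\label{lem-2.3}
The monodromy $\pi_1(\cT)\to\Mod_{3,6}$ of the pointed curves $(\Sigma,p_1,\dots,p_6)$ is surjective.
\end{lemma}

\begin{proof}
Let $\cU$ be the space of smooth quartics in $\Pi$ with six distinct ordered points. The non-hyperelliptic locus of Teichm\"uller space is connected, and so is $PGL_3(\mC)$. Hence $\pi_1(\cU)\to\Mod_{3,6}$ is surjective.

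Consider the map $\cU\to\Pi^6$. Outside a subset of codimension $2$, the six points are distinct and no four are collinear. Such points impose independent conditions on cubics, so their ideal sheaf is generated by quartics. By Bertini's theorem the fiber $\cU_p$ over such a sextuple $p$ is a nonempty open subset of $\mP^8$. By Proposition~\ref{pro-pi}(2), the map $\pi_1(\cU_p)\to\pi_1(\cU)$ is surjective for general $p$.

Six general lines meet $\Pi$ in a general sextuple $p$. By Proposition~\ref{pro-pi}(1), $\pi_1(\cU_p)$ is generated by loops in the pencil of Lemma~\ref{lem-2.2}. These loops can be chosen to avoid the finitely many singular quartic surfaces, and then they are loops in $\cT$.
\end{proof}

\begin{theorem}
\label{thm-2.1}
Let $(P,\Sigma,\ell_i)$ and $(P',\Sigma',\ell_i')$ be K3 surfaces with six lines. Then every orientation-preserving diffeomorphism $\varphi:\Sigma\to\Sigma'$ with $\varphi(p_i)=p_i'$ extends to a framed diffeomorphism $\Phi:P\to P'$ with $\Phi(\ell_i)=\ell_i'$ for all $i$.
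\end{theorem}

\begin{proof}
Both surfaces deform to members of the connected family $\cT$, so parallel transport gives a framed diffeomorphism $\Phi$ preserving the lines. By Lemma~\ref{lem-2.3} we can insert a loop in $\cT$ so that $\Phi|_\Sigma$ is isotopic to $\varphi$ relative to the marked points. An isotopy of $\Sigma'$ fixing the $p_i'$ extends to an isotopy of $P'$ preserving the $\ell_i'$. Composing with it, we get $\Phi|_\Sigma=\varphi$, and $\Phi$ remains framed.
\end{proof}

\bigskip

\section{Deformations of a pencil of genus three}
\label{sec-3}

Throughout this section $X$ is a minimal surface of general type with $K^2=7$, $p_g=4$ and $q=0$. Every deformation of $X$ is again such a surface~\cite{BHPV}.

\medskip

\noindent{\bf Definition.} A line bundle $L$ on $X$ is {\it special} if
\[
L^2=1,\qquad K\cdot L=3,\qquad h^0(L)\ge2,\qquad h^0(K-L)\ge2 .
\]

\medskip

We first describe the surfaces which carry a special line bundle.

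\begin{lemma}
\label{lem-3.1}
Let $\Gamma$ be a section of a fibration of a smooth surface. Let $V$ be a divisor supported on a negative definite configuration of $(-2)$-curves in fibers. Then $(\Gamma+V)^2\le\Gamma^2$.
\end{lemma}

\begin{proof}
Write $V=\alpha_1+\dots+\alpha_n$ as a sum of roots with $n$ minimal. Then $\alpha_i\cdot\alpha_j\le0$, since otherwise $\alpha_i+\alpha_j$ is a root or zero. So $V^2\le-2n$. A positive root is bounded by a fundamental cycle, and hence by a fiber. Thus $\Gamma\cdot\alpha_i\le1$, and $2\Gamma\cdot V+V^2\le0$.
\end{proof}

\begin{lemma}
\label{lem-3.2}
If $L$ is special, then the moving part of $|L|$ is not a base point free pencil $|F|$ of genus $2$.
\end{lemma}

\begin{proof}
Suppose that $L=F+A$ with $A\ge0$. The effective classes $L$ and $K-L$ have positive squares and $K\cdot F=2$, so both have degree $1$ on $F$. Hence the moving part of $|K-L|$ is vertical, and $K-L=F+A'$ with $A'\ge0$. We have $K\cdot A=1$, $A^2=-1$ and $A'^2=0$. Write $A=\Gamma+V$ and $A'=\Gamma'+V'$, where $\Gamma,\Gamma'$ are sections and $V,V'$ are vertical.

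If $K\cdot\Gamma=1$, then $V$ consists of $(-2)$-curves, and Lemma~\ref{lem-3.1} gives $A^2\le-3$. So $\Gamma$ is a $(-2)$-curve and $(A+A')\cdot\Gamma=-2$. If $\Gamma'\ne\Gamma$, then $V\cdot\Gamma=0$ and $A^2\le-2$. So $\Gamma'=\Gamma$ and $(V+V')\cdot\Gamma=2$. The values of $A^2$ and $A'^2$ now force
\[
V\cdot\Gamma=V'\cdot\Gamma=1,\qquad V^2=-1,\qquad V'^2=0 .
\]
By Zariski's lemma $V'$ is a fiber. Therefore $K=3F+2\Gamma+V$ and $K\cdot V=1$.

Let $F_0$ be the fiber containing the component of $V$ which is not a $(-2)$-curve. Write $V-F_0=E-E'$ with $E,E'\ge0$ having no common component. Then $E$ consists of $(-2)$-curves and $-1=(E-E')^2\le E^2$. So $E=0$, that is, $V\le F_0$.

We have $h^0(K+F)=6$, and the $5$-dimensional subspace coming from $H^0(4F)$ vanishes on $\Gamma$. Since $(K+F)\cdot\Gamma=1$, the system $|K+F|$ has a base point $x\in\Gamma$. Let $F_1$ be the fiber through $x$, and let $\Theta$ be its component through $x$, which has multiplicity one. As $q=0$, the map $H^0(K+F)\to H^0(\omega_{F_1})$ is surjective, so $x$ is a base point of $\omega_{F_1}$. By duality there is a function on $F_1$ whose only pole is a simple pole at $x$. Multiplication by it preserves $H^0(\omega_{F_1})$ and lowers the order of vanishing at $x$. Hence all sections of $\omega_{F_1}$ vanish on $\Theta$.

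Thus $\Theta$ is a fixed component of $|K+F|$. So $\Theta\le V$ and $F_1=F_0$, and $\Theta$ is also fixed in $|K+V|$. The map $H^0(K+V)\to H^0(\omega_V)$ is surjective and $p_a(V)=1$, so $H^0(\omega_{V-\Theta})\ne0$. Therefore $V-\Theta$ is not supported on $(-2)$-curves, and $\Theta$ must be a $(-2)$-curve. Then $0=K\cdot\Theta=2+V\cdot\Theta$ gives $(V-\Theta)^2=1$, contradicting Zariski's lemma.
\end{proof}

\begin{proposition}
\label{pro-3.1}
Let $L$ be special and let $M$ be its moving part. Then $M$ is special, $h^0(M)=h^0(K-M)=2$ and $h^1(M)=0$. The pencil $|M|$ has one simple base point $p$, and its general member $C$ is a smooth curve of genus $3$ which the canonical map sends onto a line. The canonical map has degree $2$ if $C$ is hyperelliptic, and degree $3$ otherwise. Moreover, one of the following holds for the multiplication map
\[
\mu:H^0(M)\otimes H^0(K-M)\to H^0(K).
\]
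\begin{enumerate}
\item[(a)] $\mu$ is an isomorphism, and $C$ is hyperelliptic.
\item[(b)] $\mu$ has rank $3$, and $K=2M+D$ with $D\ge0$. Every smooth member of $|M|$ has canonical class $4p$. If $C$ is hyperelliptic, then all sections of $K$ vanish on $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
By adjunction and the index theorem, an irreducible curve $G$ with $G^2\ge0$ and $K\cdot G\le3$ has $(G^2,K\cdot G)=(0,2)$ or $(1,3)$. So the general member of $|M|$ is irreducible, and Lemma~\ref{lem-3.2} gives $M^2=1$ and $K\cdot M=3$. A general pencil in $|M|$ has one simple base point $p$, so $C$ is smooth of genus $3$. Also $h^0(M)\le1+h^0(C,p)=2$.

We have $h^0(K-M)\ge h^0(K-L)\ge2$. If $h^0(K-M)\ge3$, then the canonical map contracts $C$. In that case $K-3M$ is effective and $K^2\ge9$, which is false. So $h^0(K-M)=2$, and $\chi(M)=4$ gives $h^1(M)=0$. It follows that $|K|$ cuts the complete pencil $|K_C-p|$ on $C$. The rational function defining $|M|$ is a ratio of canonical forms. Hence the degree of the canonical map is that of the map given by $|K_C-p|$, which is as stated.

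Let $a_0,a_1$ be a basis of $H^0(M)$. If $H^0(K-2M)=0$, then $\mu$ is injective, because a relation $a_0b_1=a_1b_0$ implies $b_i=za_i$ with $z\in H^0(K-2M)$. In this case $|K-M|$ cuts a pencil of degree $2$ on $C$, and (a) holds.

Otherwise $K=2M+D$ with $D\ge0$, and $\mu$ has rank $3$. We have $K\cdot D=M\cdot D=1$ and $D^2=-1$. Write $D=\Gamma+V$, where $\Gamma$ is the component meeting $C$ and $M\cdot V=0$. If $K\cdot\Gamma=0$, then $D\cdot\Gamma=-2$ and $V^2=1$, contrary to the index theorem. So $K\cdot\Gamma=1$ and $V$ consists of $(-2)$-curves. If $p\notin\Gamma$, then $\Gamma$ is a section of the fibration obtained by blowing up $p$, and Lemma~\ref{lem-3.1} gives $D^2\le-3$. Hence $p\in\Gamma$. So $D$ cuts $p$ on every smooth member of $|M|$, and $K+M=3M+D$ cuts $4p$.

If $C$ is hyperelliptic, then $p$ is a Weierstrass point and a base point of $|K_C-p|=|3p|$. Since $C\cap D$ is the reduced point $p$, every section of $K$ restricts on $D$ to a section of $\cO_D(K-M)$. But $h^0(M)=h^0(K-M)$ and $h^1(M)=0$, so the sequence
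\[
0\to\cO_X(M)\to\cO_X(K-M)\to\cO_D(K-M)\to0
\]
shows that $H^0(\cO_D(K-M))=0$.
\end{proof}

The next proof uses the semiregularity principle~\cite{Blo}, in the elementary form that the sections of a line bundle annihilate its obstruction class.

\begin{proposition}
\label{pro-3.2}
Let $X$ and $M$ be as in Proposition~\ref{pro-3.1}, and assume that the canonical map has degree $2$. Let $\pi:\cX\to\Delta$ be a smooth proper family over a disk with central fiber $X$. Then $M$ extends to a line bundle on $\cX$.
\end{proposition}

\begin{proof}
Put $R=\mC[t]/(t^m)$, and let $X_R$ be the restriction of the family to $R$. For a line bundle $J$ on $X_R$, let $o(J)\in H^2(\cO_{X_R})$ be the obstruction to extending it over $\mC[t]/(t^{2m})$. Its reduction $\bar o(J)\in H^2(\cO_X)$ is the obstruction to extending $J$ over $\mC[t]/(t^{m+1})$. The map $o$ is additive and vanishes on the relative canonical bundle $K_R$. Moreover
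\begin{equation}
\label{eq-semi}
s\cdot o(J)=0 \ \text{ in } H^2(J)\qquad\text{for every } s\in H^0(J).
\end{equation}
Indeed, lift the transition functions and the local expressions of $s$, so that $g_{ij}g_{jk}=g_{ik}(1+t^mo_{ijk})$ and $s_i=g_{ij}s_j+t^mc_{ij}$. Then $s\cdot o_{ijk}$ is, up to sign, the coboundary of $c_{ij}$.

Assume that $M$ extends to $M_R$ on $X_R$, and put $o=o(M_R)$. We claim that $\bar o=0$. Since $h^1(M)=h^1(K-M)=h^1(K)=0$, the modules $H^0(M_R)$, $H^0(K_R-M_R)$ and $H^0(K_R)$ are free of ranks $2$, $2$ and $4$. By duality $o$ is an $R$-linear form on $H^0(K_R)$. By \eqref{eq-semi} it vanishes on the image of
\[
\mu_R:H^0(M_R)\otimes_R H^0(K_R-M_R)\to H^0(K_R).
\]
In case (a) the map $\mu_R$ is surjective, so $o=0$. In case (b) its cokernel is $R/(t^j)$ with $1\le j\le m$. If $j<m$, then $t^jo=0$ implies $\bar o=0$.

If $j=m$, then the kernel of $\mu_R$ contains an element $a_0\otimes b_1-a_1\otimes b_0$ which is nonzero modulo $t$, where $a_0,a_1$ is a basis of $H^0(M_R)$. The sections $a_0,a_1$ form a regular sequence at their only common zero. Hence $b_i=za_i$ for some $z\in H^0(K_R-2M_R)$, whose reduction $\bar z$ defines $D$. Applying \eqref{eq-semi} to $z$ and reducing modulo $t$, we get $\bar z\cdot\bar o=0$. By Serre duality, $\bar o$ vanishes on $\bar z\cdot H^0(K-D)$. This is all of $H^0(K)$ by Proposition~\ref{pro-3.1}(b), and the claim follows.

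Thus $M$ extends to every order. The image of $c_1(M)\in H^2(\cX,\mZ)$ in $H^2(\cO_\cX)=H^0(\Delta,R^2\pi_*\cO_\cX)$ is a section of a vector bundle vanishing to infinite order at $0$, so it is zero. Since $q=0$, the exponential sequence gives the required extension.
\end{proof}

\begin{theorem}
\label{thm-3.1}
Suppose that $X$ has a special line bundle and a canonical map of degree $2$. Then the same is true for every surface deformation equivalent to $X$.
\end{theorem}

\begin{proof}
It is enough to consider a smooth proper family $\cX\to\Delta$ over a disk with $X_0=X$. By Proposition~\ref{pro-3.2}, $M$ extends to a family of line bundles $L_t$. The sections of $M$ and $K-M$ extend to nearby fibers because $h^1(M)=h^1(K-M)=0$. The conditions $h^0\ge2$ define closed analytic subsets of $\Delta$, so $L_t$ is special for every $t$. By Proposition~\ref{pro-3.1}, we have $h^0(L_t)=h^0(K-L_t)=2$, and the canonical map of $X_t$ has degree $2$ or $3$. We show that each of these two conditions on $t$ is open.

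Let $a_0,a_1$ be a basis of $H^0(L_t)$, and let $b\in H^0(K-L_t)$ and $\omega\in H^0(K)$. If the rational map $(a_0b:a_1b:\omega)$ to $\mP^2$ is dominant, then restriction to $C$ shows that it has the same degree as the canonical map. If this degree is $3$ at $t_0$, extend the four sections to nearby fibers. The three reduced preimages of a general point persist, so the degree is $3$ near $t_0$.

Suppose that the degree is $2$ at $t_0$. Apply Proposition~\ref{pro-3.2} at $t_0$ to extend the moving part of $L_{t_0}$ to a family $M_t$. For $t$ near $t_0$, the bundle $M_t$ is special and $|M_t|$ has a single base point $p_t$. Case (b) is defined by $\det\mu_t=0$. If this determinant does not vanish identically, then all nearby $t\ne t_0$ are in case (a), and the degree is $2$.

Otherwise, the smooth members $C$ of the pencils $|M_t|$ form a connected family of curves with theta characteristics $\cO_C(2p_t)$. The parity of $h^0(C,2p_t)$ is constant in such a family~\cite{Ati,Mum}; this is the invariant which separates the two kinds of curves with $K_C=4p$ in~\cite{KZ}. It is even at $t_0$. So $h^0(C,2p_t)=2$ for all $t$ near $t_0$, and the degree is again $2$.
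\end{proof}

\bigskip

\section{A construction of the two surfaces}
\label{sec-4}

Let $f$ and $f'$ be the classes of the two rulings of $Q=\mP^1\times\mP^1$, and put $H=f+f'$. Fix a smooth curve $E_0\in|2H|$. Choose three lines $R_1,R_2,R_3$ transversal to $E_0$ in one of the following ways.

\medskip

\noindent{\it Type} I: $R_1,R_2,R_3$ are distinct members of $|f|$.

\noindent{\it Type} II: $R_3\in|f'|$, and $R_1,R_2\in|f|$ pass through the two points of $R_3\cap E_0$.

\medskip

Let $Y$ be the blow-up of $Q$ at the points of $E_0\cap(R_1\cup R_2\cup R_3)$. There are six of them in type I and four in type II. In both cases the proper transforms $N_i$ of the $R_i$ are disjoint $(-2)$-curves. We put
\[
N=N_1+N_2+N_3,\qquad \cL=H-K_Y .
\]
The proper transform of $E_0$ is an irreducible anticanonical curve of positive square, so $-K_Y$ is nef. Since $(2H+N)\cdot N_i=0$, the class $2H+N$ is also nef. On a rational surface with an effective anticanonical divisor, a nef class of anticanonical degree at least $2$ is base point free and has $h^1=0$ (Theorem III.1 in~\cite{Har}). In particular, $|-2K_Y|$, $|2\cL|$ and $|2\cL+N|$ are base point free.

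We define two surfaces from $Y$. First, let $S\to Y$ be the double cover branched over a smooth curve $B\in|2\cL|$ transversal to $N$. Since $B\cdot N_i=2$, the preimages $C_i$ of the $N_i$ are three disjoint smooth rational curves with $C_i^2=-4$.

Second, let $B'\in|2\cL+N|$ be a smooth curve disjoint from $N$, and let $\rho:\tilde X\to Y$ be the double cover branched over $B'+N$. Then $\rho^*N_i=2E_i$ for $(-1)$-curves $E_i$. Let $X$ be the surface obtained by contracting them. We write $X_{\rm I}$ or $X_{\rm II}$ according to the type. For fixed $Y$, the choices of $B$ and of $B'$ form connected families.

\begin{lemma}
\label{lem-4.1}
The surface $X$ has ample canonical class, $K^2=7$, $p_g=4$ and $q=0$. Its canonical map has degree $2$ onto $Q$. The surface $X_{\rm II}$ has a special line bundle, and $X_{\rm I}$ has none.
\end{lemma}

\begin{proof}
We have $K_{\tilde X}=\rho^*(H+N)$, so $K_X$ pulls back to $\rho^*(H+\frac12N)$. The class $H+\frac12N$ has square $7/2$ and is positive on every curve except the $N_i$. So $K_X$ is ample and $K_X^2=7$. Next,
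\[
\chi(\cO_X)=2+\tfrac12(\cL+N)\cdot(H+N)=5,\qquad H^0(K_X)=H^0(H+N)=H^0(H).
\]
This proves the first two assertions.

In type II, the class $\rho^*f+E_3$ is orthogonal to all $E_i$, so it is the pull-back of a line bundle $L$ on $X$. We have $L^2=1$ and $K_X\cdot L=3$, and $K_X-L$ pulls back to $\rho^*f'+E_1+E_2$. So $L$ is special.

In type I we have $(B'+N)\cdot f=6$ and $(B'+N)\cdot f'=12$. The preimages of general lines of $Q$ are therefore irreducible curves of geometric genus $2$ and $5$. By Proposition~\ref{pro-3.1} there is no special line bundle.
\end{proof}

\begin{lemma}
\label{lem-4.2}
$X_{\rm I}$ is simply connected.
\end{lemma}

\begin{proof}
The pencil $|f|$ defines a fibration $X_{\rm I}\to\mP^1$ of genus $2$, which has no multiple fibers by adjunction. Hence the fundamental group of a general fiber surjects onto $\pi_1(X_{\rm I})$. It is enough to find one simply connected fiber for some choice of $B'$.

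In type I the class $2\cL+N-f=-2K_Y+f+2f'+N$ is nef, so it is base point free and has $h^1=0$. Fix a general member $f_0\in|f|$ and a point $x\in f_0$. There are curves in $|2\cL+N|$ which cut $6x$ on $f_0$, and a general one is smooth and disjoint from $N$. For this choice of $B'$, the fiber over $f_0$ consists of two smooth rational curves meeting at one point.
\end{proof}

Recall that the {\it rational blow-down} of a sphere of square $-4$ replaces its tubular neighborhood by a rational ball $B_2$. Every orientation-preserving diffeomorphism of $\partial B_2$ extends over $B_2$, so the result is well defined up to diffeomorphism~\cite{FS}. The ball $B_2$ is the Milnor fiber of the $\mQ$-Gorenstein smoothing of the singularity $\frac14(1,1)$. As in~\cite{Man}, we use this to identify the smooth type of a smoothing.

\begin{proposition}
\label{pro-4.1}
The surface $X$ is orientation-preservingly diffeomorphic to the rational blow-down of $S$ along $C_1$, $C_2$ and $C_3$.
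\end{proposition}

\begin{proof}
Let $W$ be the surface with three nodes obtained by contracting $N$. The images of $B$ and $B'$ are linearly equivalent Cartier divisors, with equations $\beta$ and $\beta'$. Consider the family of double covers $X_\lambda\to W$ given by the algebra $\cO_W\oplus\cO_W(-\cL)$ with multiplication $\beta+\lambda\beta'$. Then $X_0$ is obtained from $S$ by contracting the $C_i$. For small $\lambda\ne0$, the fiber $X_\lambda$ is one of the surfaces $X$.

Near a node we have $W=\mC^2/\pm1$, and $\cO_W(-\cL)$ is the sheaf of odd functions because $\cL\cdot N_i=1$. The function $\beta/\beta'$ has a nondegenerate quadratic part, since $B$ meets $N_i$ transversally at two points. So the family is locally
\[
\{w^2=xy+\lambda\}\,\big/\,(x,y,w)\sim(-x,-y,-w).
\]
This is the $\mQ$-Gorenstein smoothing of $\frac14(1,1)$, and the family is smooth elsewhere.
\end{proof}

It remains to compare the triples $(C_1,C_2,C_3)$ of the two types. For this we degenerate $S$. Choose a smooth curve $A\in|-2K_Y|$ disjoint from $N$, a curve $B$ as above, and a general curve $\Gamma\in|H|$. Let $a$, $b$ and $\gamma$ be their equations. Blow up $\Gamma\times\{0\}$ in $Y\times\Delta$. The new central fiber is $Y\cup\mF$, where $\mF\cong\mF_2$ meets $Y$ along its negative section $\Gamma$. Let $\cB$ be the proper transform of the divisor
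\[
\gamma^2a+t^2b=0 .
\]
Its class is $2(\cL-\mF)$. In the chart $t=u\gamma$ its equation is $a+u^2b=0$, and in the chart $\gamma=vt$ it is $v^2a+b=0$.

The forms $a|_\Gamma$ and $b|_\Gamma$ have degrees $8$ and $12$. Their product has simple roots and does not vanish at the points $x_i=\Gamma\cap N_i$. So $\cB$ cuts smooth divisors on $Y$, $\mF$ and $\Gamma$. After shrinking $\Delta$, the double cover $\cS$ branched over $\cB$ is a smooth threefold. Its fibers over $t\ne0$ are surfaces $S$ as above. Its central fiber is a normal crossing union $P\cup_\Sigma Z$, with the following pieces.

The surface $P$ is the double cover of $Y$ branched over $A$, so it is a K3 surface. The curve $\Sigma$ is the double cover of $\Gamma$ branched at $8$ points, so it has genus $3$. Since $A$ misses $N_i$, the preimage of $N_i$ consists of two disjoint rational curves $\ell_{2i-1}$ and $\ell_{2i}$, each meeting $\Sigma$ once. Thus $(P,\Sigma,\ell_1,\dots,\ell_6)$ is a K3 surface with six lines.

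The surface $Z$ is the conic bundle $w^2=v^2a|_\Gamma+b|_\Gamma$ over $\Gamma\cong\mP^1$. Its fiber $G_i$ over $x_i$ is a smooth conic meeting $\Sigma$ transversally at $p_{2i-1}$ and $p_{2i}$. The normal bundle of $\Sigma$ in $Z$ is the pull-back of $\cO_\Gamma(-2)$, so it is isomorphic to $T_\Sigma$.

Let $\cC_i\subset\cS$ be the preimage of the proper transform of $N_i\times\Delta$. It is a smooth surface transversal to $P$, $Z$ and $\Sigma$. Its general fiber is $C_i$, and its central fiber is the chain
\[
\underset{\ell_{2i-1}}{\overset{-2}{\circ}}-\underset{G_i}{\overset{0}{\circ}}-\underset{\ell_{2i}}{\overset{-2}{\circ}} ,
\]
where the self-intersection numbers are taken on $P$ and $Z$.

The next lemma is the usual description of a smoothing as a fiber sum in the sense of Gompf~\cite{Gom}. We include a proof in order to keep track of the curves.

\begin{lemma}
\label{lem-4.3}
There are tubular neighborhoods of $\Sigma$ in $P$ and in $Z$ which meet the $\ell_j$ and the $G_i$ in fibers and have the following property. The manifold $S$ is obtained by removing them and gluing the boundary circle bundles by the duality between $N_{\Sigma/P}\cong T_\Sigma^*$ and $N_{\Sigma/Z}\cong T_\Sigma$. The sphere $C_i$ is the union of the remaining parts of $\ell_{2i-1}$, $G_i$ and $\ell_{2i}$.
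\end{lemma}

\begin{proof}
Near $p_j$ the threefold $\cS$ has coordinates $(z,\gamma,u)$ in which $t=u\gamma$ and $\cC_i=\{z=0\}$. Choose a smooth retraction $r$ of a neighborhood of $\Sigma$ onto $\Sigma$ which equals $z$ near each $p_j$. Let $\xi$ and $\eta$ be the canonical sections of $\cO_\cS(Z)$ and $\cO_\cS(P)$. These bundles are dual to each other, and $\xi\eta=t$. On $\Sigma$ they restrict to $N_{\Sigma/P}$ and $N_{\Sigma/Z}$. The resulting pairing is holomorphic, so it is a constant multiple of the pairing of $T_\Sigma^*$ with $T_\Sigma$.

Near $\Sigma$, identify $\cO_\cS(Z)$ smoothly with $r^*N_{\Sigma/P}$, and $\cO_\cS(P)$ with its dual. Then $(r,\xi,\eta)$ is a diffeomorphism onto a neighborhood of the zero section of $N_{\Sigma/P}\oplus N_{\Sigma/Z}$. It takes the $\cC_i$ to the fibers over the $p_j$.

Fix a hermitian metric and a small $\delta>0$. For $0<|t|\ll\delta^2$, the set $\{\xi\eta=t,\ |\xi|,|\eta|\le\delta\}$ is a collar joining the two circle bundles by $\eta=t/\xi$. On the complement of $\{|\xi|,|\eta|<\delta\}$, the family of pairs $(\cS,\bigcup\cC_i)$ is differentiably trivial by Ehresmann's theorem.
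\end{proof}

\begin{proposition}
\label{pro-4.2}
Let $(S,C_i)$ be of type {\rm I} and $(S',C_i')$ of type {\rm II}. Then there is an orientation-preserving diffeomorphism $S\to S'$ which carries $C_i$ to $C_i'$ for $i=1,2,3$.
\end{proposition}

\begin{proof}
The tuple $(Z,\Sigma,G_1,G_2,G_3)$ depends only on two binary forms of degrees $8$ and $12$ whose product has simple roots, and on three further distinct points of $\mP^1$. These data form a connected family, which is the same for both types. So parallel transport gives a framed diffeomorphism
\[
\Psi:(Z,\Sigma,G_i)\to(Z',\Sigma',G_i').
\]
After exchanging $\ell'_{2i-1}$ and $\ell'_{2i}$ if necessary, we have $\Psi(p_j)=p_j'$ for all $j$. By Theorem~\ref{thm-2.1}, $\Psi|_\Sigma$ extends to a framed diffeomorphism
\[
\Phi:(P,\Sigma,\ell_j)\to(P',\Sigma',\ell_j').
\]

Use the tubular neighborhoods of Lemma~\ref{lem-4.3}. By the uniqueness of tubular neighborhoods, we may assume that $\Phi$ and $\Psi$ are given on them by unitary bundle maps. The isotopies needed for this preserve the curves $\ell_j$ and $G_i$, which meet the neighborhoods in fibers. Since $\Phi$ and $\Psi$ are framed and agree on $\Sigma$, one bundle map is homotopic to the inverse transpose of the other. A further isotopy, which only rotates the fibers, makes them equal. Then $\Phi$ and $\Psi$ are compatible with the gluing maps of Lemma~\ref{lem-4.3}, and together they give the required diffeomorphism.
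\end{proof}

We can now prove the theorem stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Lemma~\ref{lem-4.1}, the surfaces $X_{\rm I}$ and $X_{\rm II}$ have ample canonical class, $K^2=7$ and $p_g=4$. By Propositions~\ref{pro-4.1} and~\ref{pro-4.2}, there is an orientation-preserving diffeomorphism $X_{\rm I}\to X_{\rm II}$. Hence both are simply connected by Lemma~\ref{lem-4.2}.

By Seiberg--Witten theory, an orientation-preserving diffeomorphism of minimal surfaces of general type with $p_g>0$ preserves the canonical class up to sign~\cite{Mor}. We may choose $E_0$, the $R_i$ and $B'$ of type I to be defined over $\mR$. Then complex conjugation is an orientation-preserving diffeomorphism of $X_{\rm I}$ which reverses the canonical class. Composing with it if necessary, we get (1).

Finally, $X_{\rm II}$ has a special line bundle and a canonical map of degree $2$, whereas $X_{\rm I}$ has no special line bundle. By Theorem~\ref{thm-3.1}, they are not deformation equivalent.
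\end{proof}

\bigskip

\end{document}
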